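\documentclass[12pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{ep}{Existence Problem}
\theoremstyle{remark}
\newtheorem{rmk}[theorem]{Remark}
\numberwithin{equation}{subsection}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\Ex}{\mathbb E}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\bS}{\mathbf S}
\newcommand{\ii}{\mathrm i}
\newcommand{\step}[1]{\par\smallskip\noindent\textbf{#1}\enspace}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\Adj}{Adj}
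\allowdisplaybreaks

\begin{document}
\title[Closed $H$-surfaces for every closed 3-form]{Existence of closed $H$-surfaces for every closed 3-form in higher codimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $N$ be a closed Riemannian manifold of dimension at least four. We prove that every closed 3-form on $N$ prescribes the mean curvature vector of infinitely many closed immersed surfaces, and that these surfaces equidistribute. No genericity, curvature, smallness or topological assumption is needed. We also determine the integral homology classes which they represent: the flux of Killing fields is the only obstruction. If $N$ has no Killing fields, existence holds for non-variational prescriptions as well. The surfaces are obtained by joining a large number of closed sheets through a random network of small necks.
\end{abstract}
\maketitle
\tableofcontents

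\section{Introduction}

\subsection{Open Problems and Main Results}

The mean curvature of a soap film is dictated by the pressure around it. Yau's Problem 59 \cite{Yau} asks which functions on $\R^3$ arise as the mean curvature of a closed surface of given genus. Gao--Zhu \cite{GZ1} carried this question to a closed manifold $N$ of any dimension, where the datum $H$ assigns a normal vector to each oriented tangent plane. When $H$ comes from an exact 3-form and $\pi_1(N)$ is finite, they found a branched sphere with mean curvature vector $\lambda H$ for almost every $\lambda>0$. A given value of $\lambda$ may be exceptional, so their theorem leaves the most basic part of the question open.

\begin{ep}
Given $N$ and $H$, is there a closed surface in $N$ with mean curvature vector $H$?
\end{ep}

In codimension at least two, we answer this affirmatively for every variational $H$. A 3-form $\Omega$ defines $H$ by
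\begin{equation}\label{eq:H}
\langle H(P),Y\rangle=\Omega(Y,e_1,e_2),
\end{equation}
where $e_1,e_2$ is an oriented orthonormal basis of the plane $P$. An \emph{$H$-surface} is a smooth closed oriented immersed surface $\Sigma$, possibly disconnected, whose mean curvature vector is $H(T\Sigma)$. Branch points are not allowed.

\begin{theorem}\label{thm:1}
Let $(N,h)$ be a closed connected Riemannian manifold of dimension $n\ge4$, and let $H$ be defined by any smooth closed 3-form. Then $N$ contains infinitely many connected $H$-surfaces with distinct images. More precisely, there is a sequence of $H$-surfaces such that:
\begin{enumerate}
\item their normalized area measures converge to the Liouville probability measure on the bundle of oriented 2-planes of $N$;
\item the least genus of a component tends to infinity.
\end{enumerate}
\end{theorem}

Gao--Zhu also asked which homotopy classes contain solutions, and gave a partial answer when $\Omega=d\omega$ with $\|\omega\|_{L^\infty}<1$. The corresponding question for homology classes has a complete answer. Let $\mathfrak k$ be the space of Killing fields $\Xi$ that preserve $\Omega$. For such a field the 2-form $i_\Xi\Omega$ is closed.

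\begin{theorem}\label{thm:2}
In the setting of Theorem \ref{thm:1}, a class $\gamma\in H_2(N;\mathbb Z)$ is represented by an $H$-surface if and only if
\begin{equation}\label{eq:flux}
\int_\gamma i_\Xi\Omega=0\qquad\text{for all }\Xi\in\mathfrak k .
\end{equation}
In that case $\gamma$ contains a sequence of $H$-surfaces with property $(1)$. Condition \eqref{eq:flux} holds for every $\gamma$ when $\Omega$ is exact.
\end{theorem}

The generalized Yau problem of \cite{GZ1} is posed for tensors that need not come from a functional. We use the variational structure only to deal with symmetries. Call $H$ a \emph{prescription} if it assigns smoothly to each oriented plane $P$ a vector $H(P)\perp P$ which changes sign with the orientation. Examples are given by all 3-forms, closed or not, and by the normal parts of all sections of $\wedge^2T^*N\otimes TN$.

\begin{theorem}\label{thm:3}
Let $(N,h)$ be closed and connected, of dimension $n\ge4$, and without nonzero Killing fields. Then the conclusions of Theorem \ref{thm:1} hold for every prescription $H$. Moreover, every class in $H_2(N;\mathbb Z)$ contains a sequence of $H$-surfaces with property $(1)$.
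\end{theorem}

\begin{rmk}
The genus of our surfaces is large and is not prescribed, and we obtain neither embeddedness nor an index bound. Thus the part of the generalized Yau problem that concerns a fixed genus is not settled here. We do not know whether the hypothesis on Killing fields in Theorem \ref{thm:3} can be removed.
\end{rmk}

\subsection{Backgrounds}

In codimension one, Zhou--Zhu \cite{ZZ1,ZZ2} produced closed hypersurfaces of any constant, and of generic prescribed, mean curvature. Bellettini--Wickramasekera \cite{BW} treated nonnegative functions by the Allen--Cahn method. In these theories a hypersurface bounds a region, so the volume term of the functional is bounded and the min-max value controls the area. No such bound is available in higher codimension. Gromov \cite{Gro} has drawn attention to the existence question there.

The area bound is also missing in the mapping approach, where it is recovered for almost every value of a parameter by Struwe's monotonicity argument. This is the form of the results of Cheng--Zhou \cite{CZ1} and Gaia--Li \cite{GL} in dimension three, and of Gao--Zhu \cite{GZ1,GZ2} in general dimension.

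For $H=0$, branched solutions were found by Sacks--Uhlenbeck \cite{SU} in non-aspherical manifolds, and by Cheng--Zhou \cite{CZ2} in all closed manifolds of dimension four and five. The preprint \cite{Den} obtains two branched minimal surfaces for every metric when $n\ge4$, and a dense set of them for generic metrics.

Our proof is a gluing construction, and several of its ingredients have precedents. Spheres joined by necks, with a balancing condition on the fluxes, go back to Kapouleas \cite{Ka1}. Butscher \cite{Bu} used them for large prescribed mean curvature. We represent necks by logarithmic singularities as in Kapouleas' doublings \cite{Ka2}, and we parametrize them in the spirit of Traizet's opening of nodes \cite{Tra}. Our two-ended necks are the catenoids of Hoffman--Osserman \cite{HO}; for prescribed fluxes in $\R^3$ see Kato--Umehara--Yamada \cite{KUY}. Kahn--Markovic \cite{KM} assembled closed surfaces from equidistributed pieces. The way we use sparse sets is familiar from the spectral theory of random graphs, see Feige--Ofek \cite{FO}.

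\subsection{Settings}

Throughout, $n\ge4$, $N\subset\R^q$ isometrically, and $\Gr$ is the bundle of oriented 2-planes of $N$. The mean curvature vector $\vec H_\Sigma$ is the trace of the second fundamental form. For a measure $V$ on $\Gr$ and a vector field $Y$, put
\[
G_V(Y)=\int_{\Gr}\big(\diver_PY+\langle H(P),Y\rangle\big)\,dV(P),\qquad |Y|_i=\sum_{a\le i}|\nabla^aY|.
\]
We identify an oriented surface with its area measure on $\Gr$. We call $V$ \emph{stationary} if $G_V=0$. For a closed surface $\Sigma$,
\begin{equation}\label{eq:G}
G_\Sigma(Y)=\int_\Sigma\langle H-\vec H_\Sigma,Y\rangle .
\end{equation}
We treat two cases together:
\begin{enumerate}[label=(\Alph*)]
\item $H$ comes from a closed 3-form $\Omega$, and $\gamma$ satisfies \eqref{eq:flux};
\item $H$ is any prescription, $h$ has no nonzero Killing fields, $\gamma$ is arbitrary, and we set $\mathfrak k=0$.
\end{enumerate}

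\subsection{Basic Ideas of Constructing \texorpdfstring{$H$}{H}-surfaces}

A small sphere is far from being an $H$-surface. However, if small spheres pass through every point in every direction, their tensions can cancel, so that the superposition is stationary. Wherever a few of these sheets nearly meet, we replace them by a small neck. The neck acts as a spring and transmits force from one sheet to the others.

With enough springs, the sheets can move cheaply only all together, along a vector field of $N$. Such motions are governed by a fixed elliptic operator on $N$, which we arrange to be nondegenerate. We do not specify the sizes of the necks. They are found as part of the solution, and some of them may be zero.

\subsection{Outline of Proof}

\begin{enumerate}
\item We find a smooth stationary superposition of closed surfaces whose linearized operator has kernel $\mathfrak k$.
\item We select finitely many sheets from it and choose the positions of the necks at random.
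\item We estimate the linear system of springs, with an auxiliary restoring force added. An energy argument controls the average displacement of the sheets near any point. An expansion property of the network then controls each single sheet.
\item Schauder's fixed point theorem gives a closed surface that solves the equation up to the auxiliary force. This force is defined in terms of the first variation of the surface itself, in such a way that it must vanish.
\end{enumerate}

\subsection{Organizations}

The four steps occupy Sections \ref{sec:2}, \ref{sec:3}, \ref{sec:4} and \ref{sec:5}, respectively. The main theorems are deduced in Subsection \ref{sec:end}.

\section{Stationary Families of Closed Surfaces}\label{sec:2}

This section constructs the measure $V$ to which our surfaces will converge.

\subsection{Some Preliminaries}

A \emph{family} consists of a closed oriented surface $M$, a manifold $Z$ with a smooth compactly supported measure $m\ge0$, and a smooth map $\iota:Z\times M\to N$. We require that each $S_z=\iota(z,\cdot)$ be an immersion, and that
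\begin{equation}\label{eq:sub}
z\mapsto T_pS_z\in\Gr\quad\text{is a submersion for every }p\in M .
\end{equation}
We allow finite disjoint unions of such data and suppress the additional index. By \eqref{eq:sub}, the measure $V=\int S_z\,dm(z)$ has a smooth density on $\Gr$. We require this density to be positive.

For a normal field $\phi$ on a closed surface $S$, let $B_S(\phi,Y)$ be the derivative at $s=0$ of $G_{\exp(s\phi)}(Y)$. Differentiating \eqref{eq:G} and integrating by parts once or twice gives
\begin{equation}\label{eq:B}
|B_S(\phi,Y)|\le C\int_S(|\phi|+|\nabla\phi|)|Y|_1,\qquad |B_S(\phi,Y)|\le C\int_S|\phi|\,|Y|_2 .
\end{equation}
The second bound extends $B_S$ to $\phi\in L^1$. Let $B=\int B_{S_z}\,dm$. For a vector field $X$ with flow $\Psi_s$, put
\[
\cL(X,Y)=B(X^\perp,Y)=\frac d{ds}\Big|_{s=0}G_{(\Psi_s)_*V}(Y),
\]
where the push-forward includes the area Jacobian. This is the bilinear form of a second order operator on $N$ with smooth coefficients. Its principal symbol at $(y,\xi)$ is the quadratic form $X\mapsto\int|\xi^P|^2|X^{P^\perp}|^2\,dV_y(P)$. Hence $\cL$ is strongly elliptic and satisfies G\aa rding's inequality.

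\subsection{Existence of a Nondegenerate Stationary Family}

\begin{prop}\label{prop:family}
There is a family with $Z=Z_0\sqcup Z_+\sqcup Z_-$ such that:
\begin{enumerate}
\item $V$ is stationary, and after normalization it is as close to the Liouville measure as we wish;
\item in case \textup{(A)}, $\cL$ is symmetric with kernel $\mathfrak k$, and in case \textup{(B)} it is invertible;
\item the surfaces in $Z_0$ are null-homologous spheres on which $|\vec H_{S_z}-H|\ge1$;
\item $Z_+$ and $Z_-$ differ only in the orientation of their surfaces, which represent $\gamma$ and $-\gamma$. They are empty if $\gamma=0$.
\end{enumerate}
\end{prop}

\begin{proof}
\step{Step 1. An approximate family.}
Let $Z_0$ be the bundle of orthonormal 3-frames $z=(y;e_1,e_2,e_3)$, with its natural measure $dz$, and let $E$ be the span of the frame. Call a smooth function $\varrho$ of the unoriented space $E$ \emph{admissible} if, over each $y$, it is $L^2$-orthogonal to all the functions $E\mapsto\tr_EA$ with $A$ symmetric. For small admissible $\varrho$ and a small fixed $c_0>0$, put
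\[
m_0=\big(1+\varrho+c_0\Omega(e_1,e_2,e_3)\big)\,dz .
\]
The last term is omitted in case (B). For small $r>0$, let $B_z$ be the image under $\exp_y$ of the oriented ball of radius $r$ in $E$. We take $S_z=\partial B_z$, with the measure $r^{-2}m_0$.

If $\gamma\ne0$, represent it by an immersed surface, which is possible because $n\ge4$. Move this surface by small compositions of the flows of finitely many vector fields whose lifts span $T\Gr$. This defines $Z_\pm$, and \eqref{eq:sub} holds for them. We give both the measure $r^2m_*$, where $m_*$ is a fixed bump measure.

On $Z_0$, the map in \eqref{eq:sub} extends smoothly to $r=0$ as a surjective submersion. Hence the total measure $V_r$ has a positive density, which is smooth up to $r=0$. The limit $V_0$ is invariant under reversal of orientation and does not depend on $c_0$. Admissibility gives $\int\tr_PA\,dV_0=c\int_N\tr A$ for every field $A$. Thus $V_0$ is stationary, and its operator $\cL_0^\varrho$ is the Hessian of the mass of $\Psi_*V_0$ at $\Psi=\mathrm{id}$. All Killing fields lie in its kernel.

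\step{Step 2. For suitable $\varrho$, the kernel contains nothing else.}
Write $\Psi_s^*h=h+2sS+s^2S'+O(s^3)$. The area Jacobian on $P$ is
\[
1+s\tr_PS+s^2\big(\tfrac12\tr_PS'-|S_P^\circ|^2\big)+O(s^3),
\]
where $S^\circ_P$ is the trace-free part of $S|_P$. The average of $|S_P^\circ|^2$ over $P\subset E$ is a positive multiple of $|S^\circ_E|^2$. Therefore
\[
\cL_0^\varrho(X,X)=\cL_0^0(X,X)-c\int\varrho\,|S_E^\circ|^2\,dz,\qquad c>0 .
\]
Choose $\varrho$, in a given small $C^0$-neighborhood of zero, so that the kernel has the least possible dimension. Every admissible perturbation of the form then vanishes on the kernel, since otherwise a small multiple of it would lower the dimension. So if $X$ is in the kernel, then at each point $|S^\circ_E|^2=\tr_EA$ for some $A$ and all $E$.

Restrict to a 4-space spanned by eigenvectors of $S$, and write $E=\nu^\perp$ with $|\nu|=1$. Then $|S_E^\circ|^2$ is $\frac23S(\nu,\nu)^2$ plus a quadratic form in $\nu$. Hence the irreducible polynomial $|\nu|^2$ divides $S(\nu,\nu)^2$, and $S$ is scalar on this 4-space. It follows that $X$ is conformal.

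Along the flow of $X$ the mass is then $c\int_N(\det d\Psi_s)^{2/n}$, while $\int_N\det d\Psi_s$ is constant. So $0=\cL^\varrho_0(X,X)$ is a negative multiple of $\int(\diver X)^2$, and $X$ is a Killing field.

\step{Step 3. Correction by a diffeomorphism.}
The equation $G_{\Psi_*V_r}=0$ is a quasilinear elliptic system for $\Psi\in C^{2,1/2}$, and it depends smoothly on $r$. In case (B), the implicit function theorem gives a solution near the identity with invertible linearization.

In case (A), it is the Euler--Lagrange system of
\[
\operatorname{mass}(\Psi_*V_r)+r^{-2}\int_{Z_0}\int_{B_z}\Psi^*\Omega\,dm_0 .
\]
The second term equals $\int_N\langle\Psi^*\Omega,Q_r\rangle$, where $Q_r=cr\,\Omega+O(r^2)$ is smooth in $r$ and $c>0$. Let $\Gamma$ be the identity component of the isometry group. By Step 2, it is a nondegenerate critical manifold at $r=0$. Lyapunov--Schmidt reduction gives a function on $\Gamma$ of the form
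\[
g\mapsto \mathrm{const}(r)-\tfrac12cr\,\|g^*\Omega-\Omega\|_{L^2}^2+O(r^2)\qquad\text{in }C^2 .
\]
This function is invariant under left multiplication by the stabilizer $\Gamma_\Omega$ of $\Omega$. On $\Gamma_\Omega\backslash\Gamma$, the term of order $r$ has a nondegenerate maximum at the identity coset. So there is a critical point $\Psi$ near the identity whose Hessian has kernel exactly $\mathfrak k$.

In both cases $\Psi$ is smooth by elliptic regularity. We fix a small $r$ and replace $\iota$ by $\Psi\circ\iota$. The spheres have mean curvature of order $1/r$, which gives (3).
\end{proof}

\section{Construction of a Network of Junctions}\label{sec:3}

Each neck will join $k$ sheets, where
\[
k=2\quad\text{if }n\ge5,\qquad k=3\quad\text{if }n=4 .
\]
We first describe the Euclidean necks and the constraint which they impose on the sheets. Then we choose their positions.

\subsection{Euclidean Necks}\label{sec:neck}

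Let $\mathbf P=(P_1,\dots,P_k)$ be oriented planes in $\R^n$ with $P_i\cap P_j=0$ for $i\ne j$. Choose oriented linear isometries $I_i:\C\to P_i$ and put $A_i=\partial_zI_i$. For the complex bilinear product we have $A_i\cdot A_i=0$ and $A_i\cdot I_i(z)=\bar z/2$. The space of balanced normal forces is
\[
\cW=\Big\{a\in(\R^n)^k: a_i\perp P_i,\ \sum a_i=0\Big\}.
\]
Let $\Pi$ be the orthogonal projection onto $\cW$. We have
\begin{equation}\label{eq:split}
\cW^\perp=(P_1\times\dots\times P_k)\oplus\{(c,\dots,c):c\in\R^n\}.
\end{equation}
Let $\cW'$ be the orthogonal complement of $\cW$ in $\{\sum b_i=0\}$. The map $b'\mapsto(A_i\cdot b'_i)_i$ is injective on $\cW'$. By a dimension count, it is an isomorphism onto $\C^k$.

Fix $x_i=3i\in\R\subset\C$ for $1\le i\le k$. Given a unit vector $a\in\cW$, we consider parameters $\pi=(b',\tau)\in\cW'\times(\C^*)^k$, with $\tau_2=1$ if $k=2$. They form a space of real dimension $6k-6$. With $b=a+b'$ and $z_i=\tau_i/(x-x_i)$, put
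\[
U_0=\sum_i\big(I_i(z_i)+b_i\log|z_i|\big),\qquad
\Phi=\partial_xU_0=-\sum_i\Big(\frac{\tau_iA_i}{(x-x_i)^2}+\frac{b_i}{2(x-x_i)}\Big).
\]
Let $\mathcal Q$ be the space of meromorphic quadratic differentials on $\widehat\C$ with poles only at the $x_i$, of order at most three. It has complex dimension $3k-3$ and contains $(\Phi\cdot\Phi)\,dx^2$.

\begin{lemma}\label{lem:neck}
There is a nonempty $O(n)$-invariant open set of tuples $\mathbf P$ with the following property. For each unit $a\in\cW$ there is a parameter $\pi(a)=(0,\tau(a))$, continuous in $a$, at which $U_0$ is a conformal immersion of $\widehat\C\setminus\{x_1,\dots,x_k\}$ and the map $\pi\mapsto\Phi\cdot\Phi\in\mathcal Q$ has invertible derivative. The corresponding bounds are uniform in $\mathbf P$ and $a$.
\end{lemma}

\begin{proof}
By the implicit function theorem and the compactness of the unit sphere of $\cW$, it suffices to treat one tuple. The coefficient of $(x-x_i)^{-3}$ in $\Phi\cdot\Phi$ is $\tau_iA_i\cdot b'_i$. When $b'=0$, the coefficient of $(x-x_i)^{-2}$ is
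\begin{equation}\label{eq:coef}
\frac{|a_i|^2}4+\tau_i\sum_{j\ne i}\Big(\frac{2\tau_jA_i\cdot A_j}{(x_i-x_j)^2}+\frac{A_i\cdot a_j}{x_i-x_j}\Big).
\end{equation}
Since $k\le3$, an element of $\mathcal Q$ with at most simple poles is zero. So we need a nondegenerate zero $\tau$ of \eqref{eq:coef} at which $\Phi\,dx$ vanishes nowhere.

For $k=2$, choose planes with $A_1\cdot A_2\ne0$. Since $a_2=-a_1$, both coefficients equal $|a_1|^2/4+2\tau_1A_1\cdot A_2/(x_1-x_2)^2$. This has a simple nonzero root $\tau_1$. The form $a_1\cdot\Phi\,dx$ is a nonzero multiple of $dx/((x-x_1)(x-x_2))$, which has no zeros.

For $k=3$, choose three distinct complex lines in $\C^2=\R^4$ with their complex orientations. Then $A_i\cdot A_j=0$. A vector orthogonal to two of the planes is zero, so $a_i\ne0$, and $A_i\cdot a_j\ne0$ for $i\ne j$. The first coefficient becomes
\[
\frac{|a_1|^2}4+\tau_1(A_1\cdot a_2)\Big(\frac1{x_1-x_2}-\frac1{x_1-x_3}\Big),
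\]
and the other two are similar. Each has a simple nonzero root.

Modulo the complex span of the $A_i$, we have $-2\Phi\,dx\equiv a_1\omega_1+a_2\omega_2$, where $\omega_i=d\log\frac{x-x_i}{x-x_3}$ has no zeros. The vectors $a_1,a_2$ lie in different complex lines of $\C^2$, so they are complex linearly independent in this quotient. Hence $\Phi\,dx$ has no zeros.
\end{proof}

Fix a continuous $O(n)$-invariant function $\varpi(\mathbf P)\in[0,1]$, not identically zero, with compact support in this open set.

\subsection{Rigidity at a Point}

The next lemma says that normal displacements which stretch no neck come from a single vector.

\begin{lemma}\label{lem:rigid}
Let $P$ be a random oriented plane in $\R^n$ whose law has density between $C_0^{-1}$ and $C_0$. Let $\phi\perp P$ be a square integrable random vector, and let $(P_i,\phi_i)_{i\le k}$ be independent copies of $(P,\phi)$. Then there is $c=c(C_0)>0$ such that
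\begin{gather}
\Ex\big[\varpi\,|\Pi(f,0,\dots,0)|^2\,\big|\,P_1\big]\ge c\,|f^{P_1^\perp}|^2\qquad\text{for all }f\in\R^n,\label{eq:diag}\\
\Ex\big[\varpi\,|\Pi(\phi_1,\dots,\phi_k)|^2\big]\ge c\min_{X\in\R^n}\Ex|\phi-X^{P^\perp}|^2 .\label{eq:rigid}
\end{gather}
\end{lemma}

\begin{proof}
After reweighting the probability space, we may assume that the law of $P$ is invariant. The left side of \eqref{eq:diag} is then a nonzero $O(n-2)$-invariant quadratic form on $P_1^\perp$. This proves \eqref{eq:diag}.

In the same way, the left side of \eqref{eq:rigid} equals $c_1\|\phi\|^2+\langle T\phi,\phi\rangle$. Here $c_1>0$, and $T$ has a continuous kernel that depends only on the two planes. So $T$ annihilates $\phi-\Ex[\phi\,|\,P]$, and we may assume $\phi=\phi(P)$. Since $T$ is compact, it remains to identify the null space of the form. A null field $\phi=-T\phi/c_1$ is continuous, and $\Pi(\phi(P_1),\dots,\phi(P_k))=0$ wherever $\varpi>0$.

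For $k=3$, \eqref{eq:split} shows that the three affine planes $\phi(P_i)+P_i$ have a common point $X$. This point is determined by the first two planes. Varying the third, we get $\phi(P)=X^{P^\perp}$ for $P$ near $P_3$. By invariance $P_3$ is arbitrary, and by connectedness $X$ is the same everywhere.

For $k=2$, fix $\nu\neq0$. By invariance, each $P\subset\nu^\perp$ has a partner $P'\subset\nu^\perp$ with $\varpi(P,P')>0$, and then $\nu\cdot\phi(P)=\nu\cdot\phi(P')$. Varying $P$, we see that $\nu\cdot\phi(P)$ is locally constant among planes $P\subset\nu^\perp$, hence constant. The resulting function of $\nu$ is linear on each $P^\perp$. Any two vectors lie in some $P^\perp$, so this function is linear, and equals $X\cdot\nu$ for some $X$.
\end{proof}

\subsection{The Random Network}

From now on the family of Proposition \ref{prop:family} is fixed. The constants $c,C$ and those implicit in $\lesssim$ may depend on it. Let $\ell>0$ be small, let $o(\cdot)$ refer to $\ell\to0$, and put
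\begin{gather*}
t=\log\frac1\ell,\qquad \Lambda=t\log t,\qquad \rho=\frac{\ell}{t^2},\qquad \mu=\frac1{t\ell^2},\\
\beta=\frac1{100},\qquad \delta=\ell^{10},\qquad K=\lceil\delta^{-\dim Z-2}\rceil .
\end{gather*}
Here $\dim Z$ is the largest dimension of a component.

Cover the support of $m$ by disjoint Borel sets $Q$ of diameter at most $\delta$ and volume at least $c\delta^{\dim Z}$. Use the same sets in $Z_+$ and $Z_-$. Pick $z_Q\in Q$ and take $\lfloor Km(Q)\rfloor$ copies of $S_{z_Q}$. If $\gamma\ne0$, delete one copy coming from $Z_-$. We call the resulting surfaces $S_j$ the \emph{sheets}. Their total homology class is $\gamma$. We write $\int_\bS=K^{-1}\sum_j\int_{S_j}$.

To compare the sheets with the family, assign to a sheet coming from $Q$ the measure $m_j=m|_Q/(Km(Q))$. Let $\cX$ be the disjoint union over $j$ of the spaces $Q\times M$, with the measures $dA_{S_z}\,dm_j(z)$. The density of $m-\sum m_j$ is nonnegative and $O(\delta)$. Indeed, on each $Q$ either the density of $m$ is $O(\delta)$, or $m(Q)\gtrsim\delta^{\dim Z+1}$. In particular, the image in $\Gr$ of the measure of $\cX$ has density bounded above and below.

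We regard a normal field on the sheets as a field on $\cX$, by projecting its value at $p\in S_j$ to the normal space of $S_z$ at $p$. This causes relative errors $O(\delta)$ in all the norms below. They are dominated by the other errors and will usually not be displayed. From now on $B$ is computed on $\cX$, so that
\begin{equation}\label{eq:BL}
|B(X^\perp,Y)-\cL(X,Y)|\lesssim\delta\int_N|X|\,|Y|_2 .
\end{equation}

Divide each sheet into \emph{patches} $v$, of area comparable to $\ell^2$ and diameter $O(\ell)$. Let $v^*$ be a disc of radius $C\ell$ in the sheet which contains the $\ell$-neighborhood of $v$. Call a set of patches \emph{sparse} if each ball of radius $\ell$ in $N$ meets at most $K\ell^{n-2+\beta}$ of its members.

We perform $L=\lceil K\Lambda\ell^{-2}\rceil$ independent trials. In each trial we choose $y\in N$ according to the normalized image of the measure of $\cX$. We then choose $k$ independent points of $\cX$ according to the conditional law $\lambda_y$ over $y$. These points determine planes $P_i\subset T_yN$, and also points on the sheets, which we call the \emph{ends} of the trial.

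We keep the trial with probability $\varpi(\mathbf P)$. We discard it in any case if one of its ends lies within distance $10\rho$, on the same sheet, of an end of an earlier trial. The remaining trials $e$ are the \emph{junctions}, with data $y_e,\cW_e,\Pi_e$. The ends of a single junction have uniformly distinct tangent planes, so they lie in different patches and are also $10\rho$-separated.

For an $\R^q$-valued function $f$ on the set of patches and a trial with ends in $v_1,\dots,v_k$, we write $\Pi f=\Pi(f_{v_1},\dots,f_{v_k})$. Here $\Pi$ is the orthogonal projection of $(\R^q)^k$ onto $\cW$.

\begin{prop}\label{prop:net}
With probability $1-o(1)$, the following hold.
\begin{enumerate}[label=\textup{(\alph*)}]
\item Each patch contains at most $C\Lambda$ ends.
\item For every $f$, we have $\sum_e|\Pi_ef|^2\ge L\,\Ex[\varpi|\Pi f|^2]-o(\Lambda)\sum_v|f_v|^2$.
\item For every sparse set $U$, at most $C|U|$ junctions have two or more ends in $U$.
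\end{enumerate}
\end{prop}

\begin{proof}
The number of patches is at most $e^{Ct}$. The expected number of ends in a patch is comparable to $\Lambda=t\log t$. So Chernoff's inequality gives (a), even when the ends of all trials are counted.

\step{Step 1. Proof of (b).}
We use the matrix Bernstein inequality \cite[Theorem 1.4]{Tro} in the following form. If $0\le Y_i\le\mathrm{Id}$ are independent symmetric $d\times d$ matrices with $\|\sum\Ex Y_i\|\le b$, and if $0<x\le b$, then
\[
\mathbb P\Big(\Big\|\sum(Y_i-\Ex Y_i)\Big\|\ge x\Big)\le2d\,e^{-x^2/(3b)} .
\]
Apply it to the forms $|\Pi f|^2$ of the trials, taken to be zero for those not kept, with $b=C\Lambda$ and $x=\Lambda(\log t)^{-1/4}$. This gives (b) before any trial is discarded. It remains to show that at most $t=o(\Lambda)$ trials with an end in a given patch $v$ are discarded.

Let $\mathcal B\subset\cX$ correspond to the union of the $10\rho$-discs about the ends of all trials. Let $p_v$ be the probability that a fresh trial has an end in $v$ and an end in $\mathcal B$. The case where these are the same end contributes $O(\Lambda^2t^{-4})$ to $Lp_v$, by (a).

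The contribution of distinct ends is at most a sum of independent terms, one for each trial that enters $\mathcal B$. This sum has expectation $O(\Lambda^2t^{-4})$. By \eqref{eq:sub}, a single disc has $\lambda_y$-measure $O(\rho^2)$, so each term is $O(\Lambda\rho^2)$. By Chernoff's inequality, with probability $1-o(1)$ we have $Lp_v\le1$ for all $v$.

On this event, the conditional probabilities that the successive trials have an end in $v$ and are discarded add up to at most $1$. By the martingale form of Chernoff's inequality, the probability that this holds and $t$ such trials occur is at most $(e/t)^t$. A union bound over $v$ proves (b).

\step{Step 2. Proof of (c).}
Let $U$ be sparse, regard it also as a subset of $\cX$, and put $g(y)=\lambda_y(U)$. Then $0\le g\le1$ and $\int_Ng\lesssim|U|\ell^2/K$. The integral of $g$ over any ball of radius $C\ell$ is $O(\ell^{n+\beta})$.

Consider the map $(z,p,p')\mapsto(y,y')=(\iota(z,p),\iota(z,p'))$ for $d(p,p')\le C\ell$. In polar coordinates about $p$ and $y$ it extends smoothly to radius zero. There it is the natural map to the unit tangent bundle of $N$, which is a submersion by \eqref{eq:sub}. So the image measure has density $O(d(y,y')^{2-n})$. The Cauchy--Schwarz inequality, applied to the averages of $g\circ\iota(z,\cdot)$ over patches, now gives
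\begin{align*}
\int_Ng^2\lesssim\int_Ug\circ\iota
&\lesssim\Big(\frac{|U|\ell^2}K\Big)^{1/2}\Big(\ell^{-2}\iint_{d(y,y')\le C\ell}\frac{g(y)g(y')}{d(y,y')^{n-2}}\Big)^{1/2}\\
&\lesssim\ell^{\beta/n}\,\frac{|U|\ell^2}K .
\end{align*}
In the last step, the integral in $y'$ is split at distance $\ell^{1+\beta/n}$.

Hence the expected number of trials with two ends in $U$ is at most $\ell^{\beta/(2n)}|U|$. The probability that there are $C_1|U|$ of them is at most $(e\ell^{\beta/(2n)})^{C_1|U|}$. There are at most $\ell^{-C|U|}$ sets of this size, so a large fixed $C_1$ gives (c).
\end{proof}

We fix a network with properties (a), (b) and (c).

\section{Uniform Estimates for the Linear System}\label{sec:4}

In this section we show that a bounded force displaces every sheet by much less than the distance between neighboring junctions.

\subsection{The Linear System}

At a junction $e$ we use normal coordinates centered at $y_e$, dilated by $\rho^{-1}$. Near the $i$-th end, the sheet is a graph over $\{I_i(\zeta):|\zeta|\le4\}$, of size $O(\rho)$ in every $C^m$ norm. Let $\D_{e,i}$ be its part over the unit disc $\D$. Let $\chi$ be the indicator function of the complement of all these discs.

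On $\D_{e,i}$ we identify a normal field $\phi$ with its undilated $P_i^\perp$-component $\phi_i(\zeta)$. Let $\bar\phi_i$ be the mean of $\phi_i$ over $|\zeta|=1$, and put
\[
[\phi]_e=\Pi_e(\bar\phi_1,\dots,\bar\phi_k).
\]
A choice of \emph{springs} is a collection of linear maps $\kappa_e:\cW_e\to\cW_e$ with $\langle\kappa_ea,a\rangle\ge|a|^2/t$ and $|\kappa_e|\le20/t$. Given springs, define
\begin{gather*}
\mathcal A(\phi,\eta)=\int_\bS\nabla\phi\cdot\nabla\eta+\frac1K\sum_e\langle\kappa_e[\phi]_e,[\eta]_e\rangle,\\
\phi^\sharp=\phi+\frac1{2\pi}(\kappa_e[\phi]_e)_i\log|\zeta|\quad\text{on }\D_{e,i},\qquad \phi^\sharp=\phi\quad\text{elsewhere}.
\end{gather*}

Let $\alpha=1/2$ and $|f|_\alpha=\sup|f|+\rho^\alpha[f]_{C^\alpha}$. The H\"older seminorm is taken separately on the discs and on their complement. For continuous $\phi$, put $|\phi|_{1,\alpha}=\rho^{-1}\sup|\phi|+|\nabla\phi|_\alpha$. A \emph{source} is a functional
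\[
F(\eta)=\int_\bS(f\cdot\eta+\rho\,g\cdot\nabla\eta)+\frac\rho K\sum_{e,i}\int_{\partial\D_{e,i}}g'\cdot\eta ,
\]
with size $|F|_*=\sup|f|+|g|_\alpha+|g'|_\alpha$. The trace inequality gives
\begin{equation}\label{eq:source}
|F(\eta)|\lesssim|F|_*\int_\bS(|\eta|+\rho|\nabla\eta|).
\end{equation}

Next we remove the kernel of $\cL$. Let $\Xi_1,\Xi_2,\dots$ be a basis of $\mathfrak k$, and let $(X,Y)_V=\int X^\perp\cdot Y^\perp\,dV$. Put
\begin{align*}
\cL_+(X,Y)&=\cL(X,Y)+\sum_b(X,\Xi_b)_V(\Xi_b,Y)_V,\\
B_+(\phi,Y)&=B(\phi,Y)+\sum_b\Big(\int_\cX\phi\cdot\Xi_b\Big)(\Xi_b,Y)_V .
\end{align*}
By Proposition \ref{prop:family}, $\cL_+$ is invertible. Its inverse is a pseudodifferential operator of order $-2$.

Let $J$ be a mollifier at scale $\ell$ for vector fields, defined by charts and a partition of unity. For a distribution $T$, let $\cG T$ be the smooth field $X$ with
\[
\cL_+(X,Y)=T(JY)\qquad\text{for all }Y .
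\]
If $Y_x$ is the Green's matrix, so that $\cL_+(X,Y_x)=X(x)$, then $\cG T(x)=T(JY_x)$. The usual kernel estimates give
\begin{equation}\label{eq:green}
|\nabla^bY_x|\lesssim d(x,\cdot)^{2-n-b},\qquad |\nabla_x^a\nabla^bJY_x|\lesssim(d(x,\cdot)+\ell)^{2-n-a-b}.
\end{equation}
Finally, for a vector field $E$ on $N$ put
\[
|E|_\dagger=\ell^{-1.7}\sup|E|+\ell^{-1}t^{-2}\sup\big(|\nabla E|+\ell|\nabla^2E|\big).
\]

\begin{prop}\label{prop:lin}
Let $\ell$ be small. For any springs, any source with $|F|_*\le t^2$ and any $E$ with $|E|_\dagger\le1$, the system
\begin{equation}\label{eq:lin}
\mathcal A(\phi,\eta)+\mu\int_\cX\chi\,X^\perp\cdot\eta=F(\eta)\quad\text{for all }\eta,\qquad X=\cG B_+(\phi^\sharp,\cdot)+E,
\end{equation}
has a unique solution $\phi\in W^{1,2}$. It satisfies
\begin{equation}\label{eq:est}
\sup|\phi|\lesssim\ell^{1.7},\qquad|\nabla\phi|_\alpha+\rho^{-1}\max_e|[\phi]_e|\le\ell^{0.9}.
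\end{equation}
\end{prop}

\subsection{Proof of the Uniform Estimate}

Let $\phi_v\in\R^q$ be the mean of $\phi$ over $v^*$. Suppose that the $i$-th end of $e$ lies in $v$. Since $\log(\ell/\rho)=2\log t$, comparing means over dyadic discs gives
\begin{equation}\label{eq:mean}
|\bar\phi_i-\phi_v|^2\lesssim\log t\int_{v^*}(|\nabla\phi|^2+|\phi|^2).
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:lin}]
In Steps 1 to 4 we suppose that $\phi$ solves \eqref{eq:lin} with $E=0$ and $|F|_*\le1$, and we prove that
\begin{equation}\label{eq:apriori}
|\phi|_{1,\alpha}\le\ell^{0.95}.
\end{equation}

\step{Step 1. The field $\phi$ is close to $X^\perp$.}
Fix $y_0\in N$. Put $R=t\ell$ and
\[
w=\big(1+d(\cdot,y_0)/R\big)^{\beta-n}.
\]
Then $|\nabla w|\lesssim w/R$ and $\int_Nw\lesssim R^{n-\beta}$. Moreover, $w$ is a Muckenhoupt $A_2$ weight whose constant is independent of $\ell$ and $y_0$. Let $\|\cdot\|$ be the $L^2(w)$ norm on $N$, on $\cX$ or on the sheets, and put
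\[
\cE^2=\|\nabla\phi\|^2+\frac1{Kt}\sum_ew(y_e)|[\phi]_e|^2 .
\]
Clearly $\|\phi^\sharp-\phi\|\lesssim\rho\cE$. We claim that
\begin{equation}\label{eq:close}
\|\phi-X^\perp\|\lesssim\ell\sqrt{\log t}\,\cE+o(1)\|\phi\|.
\end{equation}

Let $X_0(y)$ be the minimizer in \eqref{eq:rigid} for the law $\lambda_y$. Then $\|X_0\|\lesssim\|\phi\|$. Let $f_v=w_v^{1/2}\phi_v$, where $w_v$ is a value of $w$ on $v$. On each patch, $w$ varies by a factor $1+O(1/t)$. We apply \eqref{eq:rigid} and the Poincar\'e inequality on $v^*$, and then Proposition \ref{prop:net}(b):
\begin{align*}
\|\phi-X_0^\perp\|^2&\lesssim\Ex[\varpi|\Pi f|^2]+\ell^2\cE^2+o(1)\|\phi\|^2\\
&\lesssim\frac{\ell^2}{K\Lambda}\sum_e|\Pi_ef|^2+\ell^2\cE^2+o(1)\|\phi\|^2 .
\end{align*}
By \eqref{eq:mean} and Proposition \ref{prop:net}(a), the right side is at most $C\ell^2\log t\,\cE^2+o(1)\|\phi\|^2$. So \eqref{eq:close} holds with $X_0$ in place of $X$.

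Now let $Y$ solve $\cL_+(\cdot,Y)=\int_Nw\langle X-X_0,\cdot\rangle$. Calder\'on--Zygmund operators, and so pseudodifferential operators of order zero, are bounded on weighted $L^2$ spaces in terms of the $A_2$ constant \cite{CF}. Therefore
\[
\|Y\|_{W^{2,2}(1/w)}\lesssim\|X-X_0\|,\qquad\|JY-Y\|_{W^{1,2}(1/w)}\lesssim\ell\|X-X_0\| .
\]
By the definition of $X$,
\begin{align*}
\|X-X_0\|^2={}&B_+(\phi^\sharp-\phi,JY)+B_+(\phi,JY-Y)+B_+(\phi-X_0^\perp,Y)\\
&+\big(B_+(X_0^\perp,Y)-\cL_+(X_0,Y)\big).
\end{align*}
We use the first bound of \eqref{eq:B} for the second term, the second bound for the first and third terms, and \eqref{eq:BL} for the last. The finite rank parts obey the same weighted bounds, because $\int w\int w^{-1}\lesssim1$. We obtain
\[
\|X-X_0\|\lesssim\ell(\cE+\|\phi\|)+\|\phi-X_0^\perp\| ,
\]
which proves \eqref{eq:close}.

\step{Step 2. Averages over small balls.}
On the sheets, modify $w$ within the doubled discs so that it equals $w(y_e)$ on each $\D_{e,i}$. The gradient bound is preserved. Test \eqref{eq:lin} with this weight times $\phi$. By \eqref{eq:source} and \eqref{eq:close},
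\begin{align*}
\cE^2+\mu\|\chi\phi\|^2\lesssim{}&\big(R^{-1}+\mu\ell\sqrt{\log t}\big)\|\phi\|\,\cE+o(\mu)\|\phi\|^2\\
&+R^{(n-\beta)/2}(\|\phi\|+\rho\cE).
\end{align*}
The Poincar\'e inequality on the doubled discs gives $\|\phi\|\lesssim\|\chi\phi\|+\rho\cE$. We have $R^{-1}+\mu\ell\sqrt{\log t}=o(\sqrt\mu)$ and $\mu\rho^2=o(1)$. Hence
\begin{equation}\label{eq:energy}
\cE^2+\mu\|\phi\|^2\lesssim\mu^{-1}R^{n-\beta}.
\end{equation}

Since $y_0$ is arbitrary, the mean of $|\phi^\sharp|$ over the part of $\cX$ above any $\ell$-ball is at most $t^C\ell^{2-\beta/2}$. By \eqref{eq:B} and \eqref{eq:green}, $\sup|X|\le t^C\ell^{2-\beta/2}$. Thus
\begin{equation}\label{eq:local}
\mathcal A(\phi,\cdot)=F',\qquad|F'|_*\le\ell^{-\beta}.
\end{equation}
Put
\[
\cN(v)=\int_{v^*}(|\nabla\phi|^2+\ell^{-2}|\phi|^2),\qquad U=\{v:\cN(v)>\ell^{4-3\beta}\}.
\]
By \eqref{eq:energy}, each $\ell$-ball meets at most $t^CK\ell^{n-2+2\beta}$ patches of $U$.

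\step{Step 3. An inequality on a single sheet.}
Form a multigraph on the set of patches, with an edge for each pair of ends of a junction. Let $\Adj$ be its adjacency matrix, and put
\[
\cE_v^2=\int_{v^*}|\nabla\phi|^2+\frac1t\sum_{e\text{ with an end in }v}|[\phi]_e|^2 .
\]
By \eqref{eq:mean}, $|\bar\phi_i|^2\lesssim\log t\,\cN(v)$ for an end in $v$.

Apply Proposition \ref{prop:net}(b) to the function $f$ that equals $\phi_v$ at $v$ and vanishes elsewhere. At every point of $v$, the vector $\phi_v$ is normal up to an error $O(\ell\,\cN(v)^{1/2})$. So \eqref{eq:diag} gives
\[
\sum_e|\Pi_ef|^2\ge c\Lambda|\phi_v|^2-o(\Lambda)\cN(v).
\]
On the other hand, if the $i$-th end of $e$ lies in $v$, then
\[
|\Pi_ef|\le|[\phi]_e|+|\phi_v-\bar\phi_i|+\sum_{j\ne i}|\bar\phi_j| .
\]
We combine these inequalities with \eqref{eq:mean} and the Poincar\'e inequality, and obtain
\begin{equation}\label{eq:coercive}
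\cN(v)\lesssim\log t\;\cE_v^2+t^{-1}(\Adj\cN)(v).
\end{equation}

Fix a patch $v_0$. Let $\vartheta=\exp(-d(\cdot,v_0)/(\ell\log t))$ on the sheet of $v_0$, where $d$ is the intrinsic distance, and let $\vartheta=0$ on the other sheets. Make $\vartheta$ constant on each disc as before, and test \eqref{eq:local} with $\vartheta\phi$. The spring term of the $i$-th end of $e$ is at least
\[
\frac{\vartheta}{Kt}\Big(\frac12|[\phi]_e|^2-C\sum_{j\ne i}|\bar\phi_j|^2\Big).
\]
Writing $\vartheta_v$ for a value of $\vartheta$ on $v$, we get
\[
\sum_v\vartheta_v\cE_v^2\lesssim\sum_v\vartheta_v\Big(\frac{\cN(v)}{(\log t)^2}+\frac{\log t}t(\Adj\cN)(v)+\ell^{2-\beta}\cN(v)^{1/2}\Big).
\]
Insert this in the $\vartheta$-weighted sum of \eqref{eq:coercive}, and absorb the terms that contain $\cN(v)$. Let $W$ be the matrix with entries $\vartheta_v$, indexed by $(v_0,v)$. Its row and column sums are $O((\log t)^2)$. We conclude that, at every patch,
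\begin{equation}\label{eq:iterate}
\cN\lesssim\frac{(\log t)^2}t\,W\Adj\cN+\ell^{4-3\beta}.
\end{equation}

\step{Step 4. No sheet is exceptional.}
Let $U'$ consist of $U$ and its neighbors. By Step 2 and Proposition \ref{prop:net}(a), $U'$ is sparse. By Proposition \ref{prop:net}(c), every nonempty subset of $U'$ has a vertex of degree at most $C$ within that subset. Removing such vertices one at a time, we write the restriction of $\Adj$ to $U'$ as $O+O^T$. Here $O\ge0$ has row sums at most $C$ and column sums at most $C\Lambda$. By interpolation, for $p\ge2$,
\[
\|\Adj(1_U\cN)\|_p\lesssim\Lambda^{1-1/p}\|\cN\|_p ,
\]
where the norms refer to counting measure. Also $\Adj(1_{U^c}\cN)\lesssim\Lambda\ell^{4-3\beta}$ pointwise.

Fix $p$, independent of $\ell$, so large that the number of patches is at most $\ell^{-p\beta/2}$. Then \eqref{eq:iterate} gives
\[
\|\cN\|_p\lesssim(\log t)^5\,t^{-1/p}\|\cN\|_p+\ell^{4-4\beta}.
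\]
The first coefficient tends to zero, so $\max\cN\lesssim\ell^{4-4\beta}$.

The springs in \eqref{eq:local} are therefore sources of size at most $t^C\ell^{-2\beta}$. What remains is a Laplace equation on each sheet. At scale $\rho$, the local Schauder estimates for volume and single layer potentials give $|\phi|_{1,\alpha}\le t^C\ell^{1-2\beta}$. This proves \eqref{eq:apriori}.

\step{Step 5. Existence, and the term $E$.}
For $E=0$, the system is a compact perturbation of a coercive problem on $W^{1,2}$. It is injective by \eqref{eq:apriori}, and hence uniquely solvable.

For general $E$, put $\phi=\phi'-E^\perp$. Then $X=\cG B_+(\phi'^\sharp,\cdot)+E'$, where
\[
E'(x)=\cL_+(E,Y_x-JY_x)+\big(\cL_+(E,JY_x)-B_+((E^\perp)^\sharp,JY_x)\big).
\]
We have $\|E\|_{C^1}\lesssim\ell t^2$, and \eqref{eq:split} gives $|[E^\perp]_e|\lesssim\rho\|E\|_{C^1}$. By \eqref{eq:green}, $\int|Y_x-JY_x|_1\lesssim\ell t$ and $\int|JY_x|_2\lesssim t$. It follows that $|E'|\lesssim\ell^2t^3$.

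So $\phi'$ solves the system with $E=0$ and with the source
\[
F+\mathcal A(E^\perp,\cdot)-\mu\int_\cX\chi\,\langle E'^\perp,\cdot\rangle ,
\]
whose size is $O(t^4)$. Now \eqref{eq:est} follows from \eqref{eq:apriori}.
\end{proof}

The proof applies equally to the H\"older exponent $\alpha/2$. In the corresponding norms, the solution depends continuously on $\kappa$, $F$ and $E$.

\section{Existence of Closed \texorpdfstring{$H$}{H}-Surfaces}\label{sec:5}

In this section we replace the springs by necks and prove the following result.

\subsection{The Gluing Theorem and the Equations}

\begin{theorem}\label{thm:glue}
For all small $\ell$ there is an $H$-surface $\Sigma_\ell$ in the class $\gamma$, and $K^{-1}\Sigma_\ell\to V$ as measures on $\Gr$ when $\ell\to0$.
\end{theorem}

Put $\sigma=\ell^{0.55}$, so that $\sigma^2=o(\rho)$. The unknowns are a normal field $\phi$ with $|\phi|_{1,\alpha}\le\sigma$ and, at each junction, the following data:
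\begin{itemize}
\item a force $a\in\cW$ with $|a|\le\sigma$, and a vector $d\in\R^{6k-6}$ with $|d|\le1$;
\item functions $s_i\in C^{1,\alpha}(\partial\D,\R)$ of mean zero and norm at most $\sigma$;
\item maps $v_i\in C^{1,\alpha}(\overline\D,\R^n)$ of norm at most $\rho t$.
\end{itemize}
They form a convex set $\mathcal C$, which is compact in the $C^{1,\alpha/2}$ topology. We now associate a surface, not yet closed, with each point of $\mathcal C$.

Let $\Sigma_{\rm out}$ be the graph $\exp\phi$ over the complement of the discs. In the dilated coordinates of a junction, its boundary curves are
\[
\Gamma_i(\theta)=I_i(e^{\ii\theta})+\rho^{-1}\phi_i(e^{\ii\theta})+O(\rho)\qquad\text{in }C^{1,\alpha}.
\]
Let $\cH$ denote harmonic extension to $\D$, and put
\[
u_i=\cH\big[\Gamma_i(\theta+s_i(\theta))\big]+v_i .
\]
Extend $\theta\mapsto\theta+s_i(\theta)$ to a diffeomorphism $\Theta_i$ of $\overline\D$ with $\Theta_i=\mathrm{id}+O(\sigma)$ in $C^{1,\alpha}$. The function $\rho^{-1}(\cH\phi_i)\circ\Theta_i$ solves a divergence form equation with coefficients $\mathrm{Id}+O(\sigma)$ in $C^\alpha$. By the Schauder estimate, it differs from the harmonic extension of its boundary values by $O(\sigma^2)$. Thus
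\begin{equation}\label{eq:u}
u_i=I_i+\cH\big[s_iI_i(\ii e^{\ii\theta})\big]+\rho^{-1}(\cH\phi_i)\circ\Theta_i+O(\rho t)\qquad\text{in }C^{1,\alpha}(\overline\D).
\end{equation}

Let $\varepsilon=|a|$, and suppose first that $\varepsilon>0$. Let $\bar d$ be the point nearest to $d$ in the closed ball of radius $\ell^{1/2}\varepsilon$. With $\pi$ as in Lemma \ref{lem:neck}, put
\[
(b',\tau)=\pi(a/\varepsilon)+\bar d/\varepsilon,\qquad b=a+\varepsilon b',\qquad z_i=\frac{\varepsilon\tau_i}{x-x_i}.
\]
Then $|b-a|\le\ell^{1/2}\varepsilon$. The domain of the neck is
\[
\mathcal D=\{x\in\widehat\C:|z_i|\le1\text{ for all }i\}.
\]
For $i\ge2$, let $\mathcal D_i$ be its part where $|x-x_i|<1$, and let $\mathcal D_1$ be the rest. We regard $\mathcal D_i$ as a subset of $\overline\D$ through the coordinate $z=z_i$. On $\mathcal D$ define
\[
U_i=u_i(z_i)+b_i\log|z_i|+r_i,\qquad r_i(x)=\sum_{j\ne i}\Big[u_j(z_j)+b_j\log|z_j|\Big]_{x_i}^{x}.
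\]
The logarithms cancel at $x=\infty$, because $\sum b_i=0$. Direct differentiation gives
\begin{equation}\label{eq:r}
|r_i|+|z||\nabla r_i|\lesssim\frac{\varepsilon^2}{|z|}\quad\text{for }|z|\ge C\varepsilon,\qquad \|r_i\|_{C^{1,\alpha}(1/2\le|z|\le1)}\lesssim\varepsilon^2 ,
\end{equation}
and $|U_i|+|\nabla U_i|\lesssim1$ on $\mathcal D_i$. The maps $U_i$ differ by constants. Indeed, $U_i-U_j=c_i-c_j$, where
\begin{gather*}
c_i=u_i(0)+b_i\log\varepsilon+\mathbf n_i,\\
\mathbf n_i=b_i\log|\tau_i|+\sum_{j\ne i}\big(u_j(0)-u_j(z_j(x_i))+b_j\log|x_i-x_j|\big)=O(\varepsilon).
\end{gather*}

Each $U_i$ is an immersion on $\mathcal D_i$. Where $|z|\ge C_1\varepsilon$ with $C_1$ large, its differential is close to $I_i$. On the remaining part, $\varepsilon^{-1}dU_i$ is close to the differential of the model $U_0$ of Lemma \ref{lem:neck}.

If $a=0$, we set $b$, $\bar d$, $r_i$ and $\mathbf n$ equal to zero, and we put $\mathcal D_i=\overline\D$, $U_i=u_i$ and $c_i=u_i(0)$. In either case, let $\Sigma$ be the union of $\Sigma_{\rm out}$ and of all the pieces $U_i(\mathcal D_i)$.

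In dilated coordinates, a conformal immersion has mean curvature vector $H$ exactly when it solves a system $\Delta U=\mathcal F(U,\nabla U)$. This system says that the tension field equals the area Jacobian times the rescaled $H$. It is conformally invariant, $\mathcal F$ is continuous, and $|\mathcal F|\lesssim\rho|\nabla U|^2$.

Fix $3k-3$ distinct points $x'_l\in\C$ at distance more than $1$ from the $x_i$. At each junction we impose the following equations, in which $h$ is the dilated metric.
\begin{enumerate}[label=(E\arabic*)]
\item $\Delta v_i=1_{\mathcal D_i}\mathcal F(U_i,\nabla U_i)$ in $\D$, and $v_i=-r_i$ on $\partial\D$.
\item The Fourier modes $m\ge2$ of $z^2h(\partial_zU_i,\partial_zU_i)$ on $\partial\D$ vanish.
\item If $a\ne0$, the vector $\mathbf q=\big(h(\partial_xU_1,\partial_xU_1)(x'_l)\big)_l$ vanishes.
\item $c_1=\dots=c_k$.
\end{enumerate}

For a normal field $\eta$, let $\tilde\eta=d\exp_\phi(\eta)$ be the corresponding variation of $\Sigma_{\rm out}$. Let $\nu_i$ be the outward unit conormal of $U_i$, where its value at $e^{\ii\theta}$ is placed at the point $\Gamma_i(\theta+s_i(\theta))$. Define
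\[
K\,\mathcal R(\eta)=G_{\Sigma_{\rm out}}(\tilde\eta)+\sum_{e,i}\Big(\int_{\Gamma_i}\langle\nu_i,\tilde\eta\rangle+\int_\D\nabla(\phi_i-\cH\phi_i)\cdot\nabla\eta_i\Big).
\]
The first two integrals are taken in the original metric. The last equation is
\begin{enumerate}[label=(E\arabic*),start=5]
\item $\mathcal R(\eta)+\mu\int_\cX\chi\,X^\perp\cdot\eta=0$ for all $\eta$,
\end{enumerate}
where the auxiliary force $X$ is defined in \eqref{eq:X} below.

\subsection{The Fixed Point Argument}

At each junction, put $T=-\log\max(\varepsilon,\rho)$, so that $0.55\,t\le T\le1.1\,t$. Define $\mathcal M:\cW\to(\R^n)^k$ and $\kappa$ by
\[
\mathcal Ma'=Ta'-\frac{\langle a,a'\rangle}{\max(\varepsilon,\rho)^2}\,\mathbf n,\qquad\kappa=2\pi(\Pi\mathcal M)^{-1}.
\]
Since $|\mathcal M-T|\lesssim1$, the maps $\kappa$ are springs. They depend continuously on the unknowns. With these springs, put
\begin{equation}\label{eq:X}
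\begin{gathered}
E=\cG\big(K^{-1}G_\Sigma-B(\phi^\sharp,\cdot)\big),\qquad\bar E=\frac E{\max(1,|E|_\dagger)},\\
X=\cG B_+(\phi^\sharp,\cdot)+\bar E .
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:expand}
Equations \textup{(E2)}, \textup{(E4)} and \textup{(E5)} can be written as
\begin{gather}
\sum_{m\ge2}(m-1)\hat s_i(m)e^{\ii m\theta}=\mathcal Y_i,\label{eq:E2}\\
\rho^{-1}\bar\phi_i+I_i(\ii\hat s_i(-1))-(\mathcal Ma)_i-c=\mathcal Y_i'\quad\text{for some }c\in\R^n\text{ and all }i,\label{eq:E4}\\
\int_\bS\nabla\phi\cdot\nabla\eta+\frac{2\pi\rho}K\sum_e\langle a_e,[\eta]_e\rangle+\mu\int_\cX\chi\,X^\perp\cdot\eta=F_0(\eta).\label{eq:E5}
\end{gather}
Here $\mathcal Y_i$ has only modes $m\ge2$, and throughout $\mathcal C$ we have $\|\mathcal Y_i\|_{C^\alpha}+|\mathcal Y'_i|\lesssim\rho t$ and $|F_0|_*\lesssim t$.
\end{lemma}

\begin{proof}
On $\partial\D$ we have, in $C^\alpha$,
\[
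z^2h(\partial_zU_i,\partial_zU_i)=2z^2A_i\cdot\partial_z(u_i-I_i)+(A_i\cdot b_i)z+O(\rho).
\]
We insert \eqref{eq:u} and use
\[
A_i\cdot\phi_i=0,\qquad A_i\cdot I_i(\ii e^{\ii\theta})=-\tfrac\ii2e^{-\ii\theta}.
\]
The first term on the right becomes $-\ii\sum_{m\ge2}(m-1)\hat s_i(m)z^m+O(\rho t)$. The projection onto the modes $m\ge2$ is bounded on $C^\alpha$, so we obtain \eqref{eq:E2}.

By \eqref{eq:u}, $u_i(0)=\rho^{-1}\bar\phi_i+I_i(\ii\hat s_i(-1))+O(\rho t)$. Checking the cases $\varepsilon\ge\rho$ and $\varepsilon<\rho$ separately, we find $b\log\varepsilon+\mathbf n=-\mathcal Ma+O(\rho)$. This gives \eqref{eq:E4}.

For (E5) we expand the three terms of $K\mathcal R$. First, the area integrand of a normal graph is $1+\frac12|\nabla\phi|^2$, up to terms that contain a factor $\phi$ or are of higher order in $\nabla\phi$. Hence
\[
G_{\Sigma_{\rm out}}(\tilde\eta)=\sum_j\int_{S_j}\chi\big((\nabla\phi+g)\cdot\nabla\eta+f\cdot\eta\big),
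\]
where $|f|\lesssim1$ and $|g|_\alpha\lesssim\sigma^2+\rho\sigma\lesssim\rho$. Secondly, by \eqref{eq:u} and \eqref{eq:r}, the $P_i^\perp$-component of $\nu_i$ at $\Gamma_i(\theta)$ is
\[
\rho^{-1}(\partial_r\cH\phi_i)(e^{\ii\theta})+a_i+O(\rho t)\qquad\text{in }C^\alpha .
\]
Also $\tilde\eta=\eta_i+O(\rho)\eta$, and the length element is $\rho(1+O(\rho))\,d\theta$. Thirdly, the last term equals
\[
\int_\D\nabla\phi_i\cdot\nabla\eta_i-\int_0^{2\pi}\partial_r\cH\phi_i\cdot\eta_i\,d\theta .
\]
Its first integral is $\int_{\D_{e,i}}\nabla\phi\cdot\nabla\eta$, up to a source of size $O(1)$. When we add the three terms, those with $\partial_r\cH\phi_i$ cancel, and \eqref{eq:E5} follows.
\end{proof}

\begin{prop}\label{prop:fixed}
For small $\ell$, equations \textup{(E1)--(E5)} have a solution in $\mathcal C$. It satisfies \eqref{eq:est} and
\begin{equation}\label{eq:a}
2\pi\rho\,a_e=\kappa_e[\phi]_e+O(\rho^2),\qquad|a_e|\le\ell^{0.9}.
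\end{equation}
\end{prop}

\begin{proof}
Given a point of $\mathcal C$, we define new values of the unknowns. The new $v_i$ solves the Dirichlet problem (E1) with the old right sides. Its $C^{1,\alpha}$ norm is $O(\rho)$.

Let $\mathcal P$ be the derivative of $\pi\mapsto(\Phi\cdot\Phi(x_l'))_l$ at $\pi(a/\varepsilon)$. A nonzero element of $\mathcal Q$ has at most $3k-4$ zeros, so $\mathcal P$ is uniformly invertible by Lemma \ref{lem:neck}. Since $\nabla u_j=\nabla I_j+O(\sigma)$, we have
\[
\varepsilon^{-2}\mathbf q=\mathcal P\bar d/\varepsilon+O(\ell+\sigma).
\]
The new $d$ is $\bar d-\varepsilon^{-1}\mathcal P^{-1}\mathbf q$, or zero if $a=0$. Its size is $O(\sigma\varepsilon)$, and so at most $\ell^{1/2}\varepsilon$.

The new $\phi$, $a$ and $s$ solve the linear equations \eqref{eq:E2}--\eqref{eq:E5} together with the last equation of \eqref{eq:X}. In these equations $\mathcal M,\kappa,\bar E,\mathcal Y,\mathcal Y'$ and $F_0$ keep their old values. The $\cW$-component of \eqref{eq:E4} gives the first formula of \eqref{eq:a}. Substituting it in \eqref{eq:E5}, we obtain the system \eqref{eq:lin} with $|F|_*\lesssim t$. Proposition \ref{prop:lin} therefore determines $\phi$ and $a$, with the stated bounds.

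By \eqref{eq:split}, the remaining components of \eqref{eq:E4} determine $c$ and $\hat s_i(\pm1)$. Equation \eqref{eq:E2} determines the other modes of the real function $s_i$. Thus $\|s_i\|_{C^{1,\alpha}}\lesssim\ell^{0.7}t^2$. For small $\ell$, the new point lies in $\mathcal C$.

This map is continuous in the $C^{1,\alpha/2}$ topology. The H\"older data above are bounded with exponent $\alpha$ and vary continuously in the uniform norm, so they vary continuously with exponent $\alpha/2$. When $a\to0$, the quantities $\mathbf n$, $b\log\varepsilon$, $r_i|_{\partial\D}$ and the new $d$ tend to zero. At the same time, $1_{\mathcal D_i}(U_i,\nabla U_i)$ converges to $(u_i,\nabla u_i)$ boundedly and almost everywhere. So $G_\Sigma$ and $E$ remain continuous at $a=0$, and so does the right side of (E1) in every $L^p$ with $p<\infty$.

Schauder's theorem gives a fixed point. There $|d|\le\ell^{1/2}\varepsilon$, so $\bar d=d$ and (E3) holds. The other equations hold by construction.
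\end{proof}

\begin{lemma}\label{lem:closed}
For this solution, $\Sigma$ is a closed oriented $C^{1,\alpha}$ immersed surface in the class $\gamma$. It has mean curvature vector $H$ outside $\Sigma_{\rm out}$. For every vector field $Y$,
\begin{equation}\label{eq:force}
K^{-1}G_\Sigma(Y)=-\mu\int_\cX\chi\,X^\perp\cdot\eta_Y,
\end{equation}
where $\eta_Y$ is the normal field for which $\tilde\eta_Y-Y$ is tangent to $\Sigma_{\rm out}$. If $X=0$, then $\Sigma$ is an $H$-surface.
\end{lemma}

\begin{proof}
Suppose $a\ne0$. By (E4), the $U_i$ are a single map $U$ on $\mathcal D$. On $\mathcal D_i$, the only summand of $U$ that is not harmonic is $v_i(z_i)$. So (E1) gives $\Delta U=\mathcal F(U,\nabla U)$ on $\mathcal D$, and shows that the boundary curves of $U$ are the $\Gamma_i$.

The tension field of $U$ is normal, so its Hopf differential is holomorphic. By (E2), this differential extends to an element of $\mathcal Q$, and by (E3) it is zero. If $a=0$, the Hopf differential of $u_i$ is holomorphic on $\D$ and vanishes by (E2). In both cases the pieces are conformal and have mean curvature vector $H$.

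Test (E5) with $\eta$ supported in a disc. This shows that $\phi_i$ is harmonic, so the last term of $\mathcal R$ vanishes. Next take $\eta$ supported outside the discs. This shows that $\Sigma_{\rm out}$ has bounded mean curvature, with
\[
K^{-1}\int_{\Sigma_{\rm out}}\langle H-\vec H_\Sigma,\tilde\eta\rangle=-\mu\int_\cX\chi\,X^\perp\cdot\eta .
\]

What remains of (E5) says that $\nu_i+\nu_{\rm out}$ is orthogonal to all $\tilde\eta$ along $\Gamma_i$, where $\nu_{\rm out}$ is the outward conormal of $\Sigma_{\rm out}$. Both $\nu_i$ and $-\nu_{\rm out}$ are unit normals of $\Gamma_i$ close to the radial direction. Such a vector is determined by its projection to the $(n-2)$-dimensional space of the $\tilde\eta$, which is close to $P_i^\perp$. Hence $\nu_{\rm out}=-\nu_i$. So $\Sigma$ is of class $C^{1,\alpha}$, and \eqref{eq:force} follows from \eqref{eq:G}.

The orientations of the pieces agree, and replacing discs by a neck inside a small ball does not change the homology class. Finally, if $X=0$, then $\vec H_\Sigma=H$ weakly, and $\Sigma$ is smooth by elliptic regularity.
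\end{proof}

\subsection{Vanishing of the Auxiliary Force}

\begin{proof}[Proof of Theorem \ref{thm:glue}]
Consider the solution given by Proposition \ref{prop:fixed}.

\step{Claim 1.} We have $|E|_\dagger=o(1)$, and therefore $\bar E=E$.

\smallskip
Put $\sigma_1=\ell^{0.9}$ and $r_*=C_1\sigma_1$, with $C_1$ large. Let $\vartheta$ be a cutoff function which vanishes on $[0,1]$ and equals $1$ on $[2,\infty)$. On $\D$ define
\[
\hat U_i=u_i+b_i\log\max(|z|,r_*)+\vartheta(|z|/r_*)\,r_i .
\]
This is a small Lipschitz perturbation of $I_i$, and it agrees with $U_i$ for $|z|\ge2r_*$. So its image is the graph of a Lipschitz normal field $\psi$ over $\D_{e,i}$. Extend $\psi$ by $\phi$ outside the discs. Then $\Sigma$ and the graph of $\psi$ differ by sets of area $O(\sigma_1^2\rho^2)$ at each junction.

By \eqref{eq:u}, \eqref{eq:r} and \eqref{eq:est}, the $P_i^\perp$-component of $\hat U_i$ has gradient $O(\sigma_1/\max(|z|,r_*))$. Up to an error $O(\rho t)$ in $L^1(\D)$, this component equals
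\[
\rho^{-1}\phi_i\circ\Theta_i+a_i\log|z| .
\]
The foot point of $\hat U_i(z)$ on the sheet is $\zeta=z+O(\sigma)$, and $\sigma\sigma_1=o(\rho)$. Together with \eqref{eq:a}, this gives
\[
\sup|\psi|\lesssim\ell^{1.7},\qquad
\rho^{-2}\!\int_{\D_{e,i}}|\nabla\psi|^2\lesssim\sigma_1^2t,\qquad
\rho^{-2}\!\int_{\D_{e,i}}|\psi-\phi^\sharp|\lesssim\rho^2t .
\]
Outside the discs, $|\nabla\psi|\le\sigma_1$. In particular, $K^{-1}\Sigma\to V$ as $\ell\to0$.

Let $|Y|_i^*$ denote the supremum of $|Y|_i$ over a ball of radius $C\ell$. Since $\nabla\psi$ is bounded, Taylor's formula on a sheet $S$ gives
\begin{multline*}
|G_{\exp\psi}(Y)-G_S(Y)-B_S(\psi,Y)|\\
\lesssim\int_S\big(|\nabla\psi|^2|Y|_1^*+|\psi||\nabla\psi||Y|_2^*+|\psi|^2|Y|_3^*\big).
\end{multline*}
Because $V$ is stationary, $K^{-1}\sum_jG_{S_j}(Y)=O(\delta)\int_N|Y|^*_2$. We sum over the sheets and use \eqref{eq:B} for $\psi-\phi^\sharp$. The result is
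\[
|K^{-1}G_\Sigma(Y)-B(\phi^\sharp,Y)|\lesssim\int_N\big(\ell^{1.8}t\,|Y|_1^*+\ell^2t\,|Y|_2^*+\ell^3|Y|_3^*\big).
\]
Apply this to $JY_x$ and to its derivatives in $x$. By \eqref{eq:green},
\[
|E|\lesssim\ell^{1.8}t,\qquad|\nabla E|\lesssim\ell t,\qquad|\nabla^2E|\lesssim t .
\]
This proves Claim 1.

\step{Claim 2.} We have $X=0$.

\smallskip
By Claim 1, the terms $B(\phi^\sharp,\cdot)$ in \eqref{eq:X} cancel. Using \eqref{eq:force}, we find $\Xi\in\mathfrak k$ such that
\begin{equation}\label{eq:final}
\cL_+(X,Y)+\mu\int_\cX\chi\,X^\perp\cdot\eta_{JY}=(\Xi,JY)_V\qquad\text{for all }Y .
\end{equation}
Let $\|\cdot\|$ now denote the unweighted $L^2$ norm.

In case (B), $\Xi=0$. In case (A), $\Xi$ is a Killing field, so \eqref{eq:flux} gives $G_\Sigma(\Xi)=\int_\gamma i_\Xi\Omega=0$. When $Y=\Xi$, we may therefore replace $\eta_{J\Xi}$ by $\eta_{J\Xi-\Xi}$ in \eqref{eq:final}. Since $|J\Xi-\Xi|\lesssim\ell\|\Xi\|$, we obtain in both cases
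\[
\|\Xi\|\lesssim\mu\ell\,\|X\| .
\]

Now take $Y=X$. Since $|\phi|_{1,\alpha}\le\sigma$ and $J$ mollifies at scale $\ell$,
\[
\|\chi(\eta_{JX}-X^\perp)\|\lesssim\sigma\|X\|+\ell\|\nabla X\| .
\]
The Poincar\'e inequality on the doubled discs gives
\[
\|X\|^2\lesssim\|X^\perp\|^2\lesssim\|\chi X^\perp\|^2+\rho^2\big(\|\nabla X\|^2+\|X\|^2\big).
\]
By G\aa rding's inequality, \eqref{eq:final} now yields
\[
\|\nabla X\|^2+\mu\|X\|^2\lesssim o(\mu)\|X\|^2+\mu\ell\,\|X\|\|\nabla X\|+\mu\rho^2\|\nabla X\|^2 .
\]
Since $\mu\ell^2=1/t\to0$, this forces $X=0$ for small $\ell$. By Lemma \ref{lem:closed}, $\Sigma_\ell=\Sigma$ is an $H$-surface in the class $\gamma$.
\end{proof}

\subsection{Proofs of the Main Theorems}\label{sec:end}

\begin{proof}[Proof of Theorems \ref{thm:1} and \ref{thm:3}]
Apply Theorem \ref{thm:glue} to a sequence of families from Proposition \ref{prop:family} whose normalized measures tend to the Liouville measure. Choosing $\ell$ small enough for each family, we get a sequence in the class $\gamma$ with property (1). Its union is dense in $N$, so its components have infinitely many distinct images.

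For property (2) we take $\gamma=0$, so that all sheets come from $Z_0$. Call a junction \emph{open} if $a\ne0$. Fix the family and a small radius $r_0>0$. We claim that, for small $\ell$, every disc of radius $r_0$ in a sheet contains an end of an open junction. Otherwise, along a subsequence, pieces of $\Sigma_\ell$ would converge in $C^1$ to a disc in some $S_z$ with $z\in Z_0$. That disc would have mean curvature vector $H$, which contradicts Proposition \ref{prop:family}(3).

So the number of ends of open junctions on each sheet tends to infinity, uniformly over the sheets. A component formed from $s$ sheets and $j$ open junctions has Euler characteristic $2s-2(k-1)j$, and $j/s\to\infty$. This proves (2). Since the area of the component is $O(s)$, even the ratio of genus to area tends to infinity, so the large genus is not an effect of multiple covering.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}]
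If $\Sigma$ is an $H$-surface and $\Xi\in\mathfrak k$, then $0=G_\Sigma(\Xi)=\int_\Sigma i_\Xi\Omega$. So \eqref{eq:flux} is necessary. Conversely, if \eqref{eq:flux} holds we are in case (A), and the previous proof gives a sequence in the class $\gamma$ with property (1).

Finally, let $\Omega=d\omega$. After averaging $\omega$ over the compact group $\Gamma_\Omega$, we may assume that every $\Xi\in\mathfrak k$ preserves $\omega$. Then $i_\Xi\Omega=-d\,i_\Xi\omega$ is exact, and \eqref{eq:flux} holds for every $\gamma$.
\end{proof}

\end{document}
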